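\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoi}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exe}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Hr}{\mathrm{H}}
\newcommand{\Wr}{\mathrm{W}}
\newcommand{\Ir}{\mathrm{I}}
\newcommand{\Nr}{\mathrm{N}}
\newcommand{\Rr}{\mathrm{R}}
\newcommand{\Cr}{\mathrm{C}}
\newcommand{\Gr}{\mathrm{G}}
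\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ibf}{\mathbf{I}}
\newcommand{\Wbf}{\mathbf{W}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Fsc}{\mathscr{F}}
\newcommand{\Hsc}{\mathscr{H}}
\newcommand{\Htop}{\mathrm{H}_{\mathrm{top}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Coker}{Coker}
\renewcommand{\Im}{\operatorname{Im}}

\title{Weights and the image of higher signature maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth quasi-projective real variety of dimension $d$. Using congruences at the corners of a normal crossings compactification, we define a filtration on the integral cohomology of $X(\Rb)$. We prove that it computes the image of the quadratic real cycle class map $\widetilde{\CH}^c(X,\Lc)\to\Hr^c(X(\Rb),\Zb(L))$ in every codimension $c$, up to a factor at most $12(d-c)+4$. The groups $\Hr^c(X,\Ibf^n(\Lc))$ themselves have a topological description with the same precision. An error linear in $d-c$ is unavoidable in general. There is no error when the strata of the compactification have Tate motives.
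\end{abstract}

\section{Introduction}

\paragraph*{Cycles on open complex varieties.} A rational cohomology class on a smooth complex variety can fail to be algebraic for two unrelated reasons. It may fail to extend to a smooth compactification, which is a topological matter governed by Deligne's weight filtration \cite{Del}. If it does extend, the remaining obstructions are those of the projective case, and they are the subject of the Hodge conjecture. This article separates the corresponding two contributions for the integral cohomology of real varieties. We compute the first one exactly, and we determine the order of magnitude of the second.

\paragraph*{The quadratic real cycle class map.} Let $X$ be a smooth variety of dimension $d$ over $\Rb$, let $\Lc$ be a line bundle on $X$ and put $L=\Lc(\Rb)$. Dividing signatures by $2^n$ yields the higher signature maps
\[\gamma_n^c:\Hr^c(X,\Ibf^n(\Lc))\longrightarrow\Hr^c(X(\Rb),\Zb(L))\]
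of \cite{Jac,HWXZ}. For $n=c$ they induce the quadratic real cycle class map $\widetilde\gamma^c$ on the Chow--Witt group $\widetilde{\CH}^c(X,\Lc)$, which has the same image as $\gamma_c^c$.

Lerbet \cite{Ler} proposed the determination of this image as a real counterpart of the integral Hodge conjecture. Having no candidate to play the role of the Hodge classes, he turned to exponents and conjectured that $2^{d-c}$ kills the cokernel. Benoist and Lerbet have since proved this \cite[Theorem 1.5]{BL}, and Hennig showed that the bound is attained \cite[Proposition 5.1]{Hen}. It is attained by projective varieties when $d-c\leqslant4$ \cite[Theorem 1.6]{BL}. These results describe the worst case. For a given $X$, they locate the image only within a factor $2^{d-c}$.

\paragraph*{The corner filtration.} We supply the missing candidate. Let $\overline X$ be a smooth projective compactification of $X$ whose boundary has strict normal crossings. Near a point of $\overline X(\Rb)$ where the boundary is $t_1\cdots t_r=0$, the space $X(\Rb)$ consists of $2^r$ orthants. A locally constant function on them has a unique expansion
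\[\sum_{J\subseteq\{1,\ldots,r\}}a_J\prod_{i\in J}\mathbf 1_{\{t_i<0\}},\qquad a_J\in\Zb.\]
For $k\in\Zb$, the conditions
\[a_J\equiv0\pmod{2^{|J|-k}}\quad\text{whenever }|J|>k\]
define, after twisting by $L$, a constructible sheaf $\Fsc_k$ on $\overline X(\Rb)$. We set
\begin{align*}
\Wc_k^c&=\Im\big(\Hr^c(\overline X(\Rb),\Fsc_k)\to\Hr^c(X(\Rb),\Zb(L))\big),\\
\Htop^{c,n}(X,\Lc)&=\Im\big(\Hr^c(\overline X(\Rb),\Fsc_{n-c})\to\Hr^c(\overline X(\Rb),\Fsc_{n-c+1})\big).
\end{align*}
These finitely generated groups can be read off from a triangulation. We shall see that they do not depend on $\overline X$.

\begin{theoi}
Let $X$ be a smooth quasi-projective real variety of dimension $d$, let $0\leqslant c\leqslant d$, and let $2^\nu$ be the largest power of $2$ not exceeding $12(d-c)+4$. Then
\[2^\nu\,\Wc_0^c\subseteq\Im\widetilde\gamma^c\subseteq\Wc_0^c.\]
More generally, for every $n\geqslant0$ the map $\gamma_n^c$ factors through a homomorphism
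\[\Hr^c(X,\Ibf^n(\Lc))\longrightarrow\Htop^{c,n}(X,\Lc)\]
whose kernel and cokernel are killed by $2^\nu$. This homomorphism is bijective if $\overline X$ and all intersections of boundary components have Tate motives.
\end{theoi}

See Theorem \ref{theo:main} for the full statement. Whenever $c<d$, there is a variety for which the factor $2^\nu$ cannot be replaced by any positive integer $\leqslant d-c$ (Proposition \ref{prop:optimal}). Thus the exponential part of the cokernel is entirely accounted for by the real corners at infinity, and what remains is of linear size. In particular, the bound $2^{d-c}$ is not attained by projective varieties once $d-c\geqslant7$; for $c=0$, this answers \cite[Question 1.8]{BL} in that range.

\paragraph*{Weights on real varieties.} For $c=0$, our congruences are instances of the fan congruences of Becker and Br\"ocker \cite{BB}. With coefficients in $\Zb/2$, a weight filtration for real varieties was announced by Totaro \cite{Tot} and constructed by McCrory and Parusi\'nski, who described it both by Nash constructible functions \cite{MP1} and by corners \cite{MP2}. The filtration $\Wc$ is an integral counterpart of theirs. Their purity theorem is an essential input here, and the shift by $c$ in the definition of $\Htop^{c,n}$ is a form of Deligne's \emph{d\'ecalage}. The relation between Gersten--Witt complexes and semialgebraic chains is due to Pennaneac'h \cite{Pen}. Exact comparisons between $\Ibf$-cohomology and topology were obtained for cellular varieties in \cite{HWXZ}, and for linear schemes in a range of indices in \cite{Hen}.

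\paragraph*{Contents.} Section \ref{sec:prelim} fixes notation and states the results that we use. In Section \ref{sec:nash}, we insert a complex of Nash constructible functions between the Gersten--Witt complex and the complex of semialgebraic chains, and we prove that its cohomology is $\Htop^{c,n}$. Returning from this complex to quadratic forms costs a factor $2$, times the exponent of the torsion in Witt groups of function fields. The known bound on that exponent is exponential, which is of no use here, so we prove a linear one in Section \ref{sec:torsion}. Section \ref{sec:image} contains the main theorem, its consequences and the proof of optimality.

\section{Preliminaries}\label{sec:prelim}

Varieties are quasi-projective over $\Rb$, and smooth varieties are equidimensional. A \emph{function field} is a finitely generated extension of $\Rb$. We refer to \cite{Lam} for quadratic forms and to \cite{BCR} for semialgebraic geometry.

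\subsection{Signatures over function fields}

Let $K$ be a function field and $\Sper K$ its space of orderings. For $q\in\Zb$, let $\Rr^q(K)$ be the group of continuous functions $\Sper K\to2^q\Zb$. As usual, $\Ir^q(K)=\Wr(K)$ for $q\leqslant0$. The total signature has kernel the torsion subgroup of $\Wr(K)$, and it identifies $\Wr(K)[1/2]$ with $\Rr^0(K)[1/2]$. For a finite extension $E/K$, the transfer $\tr_{E/K}$ defined by the trace corresponds to summation over the fibres of $\Sper E\to\Sper K$.

\begin{theo}\label{theo:fields}
Let $K$ be a function field and let $q\geqslant0$.
\begin{enumerate}
\item If $q>\operatorname{trdeg}(K/\Rb)$, then $\sign:\Ir^q(K)\to\Rr^q(K)$ is bijective.
\item If the signature of $w\in\Wr(K)$ lies in $\Rr^q(K)$, then it is the signature of an element of $\Ir^q(K)$.
\end{enumerate}
\end{theo}

The first assertion is \cite[Corollary 8.11]{Jac} at the generic point; see also \cite[\S2.5]{Ler}. The second is Lam's conjecture, a consequence of the Milnor conjectures proved in \cite{DM}.

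\subsection{Rost--Schmid complexes}

Let $Y$ be a smooth variety with a line bundle $\Lc$. The cohomology of $\Ibf^n(\Lc)$ is computed by the Rost--Schmid complex $\Cr(Y,\Ir^n)$ (see \cite{Fas,Mor}), where
\[\Cr(Y,\Ir^n)^p=\bigoplus_{y\in Y^{(p)}}\Ir^{n-p}(\kappa(y),\Lambda_y\otimes\Lc),\qquad\Lambda_y=\det(\mathfrak m_y/\mathfrak m_y^2)^*.\]
We leave the twist out of the notation. Replacing $\Ir^{n-p}$ by $\Rr^{n-p}$ defines a subcomplex $\Cr(Y,\Rr^n)$ of $\Cr(Y,\Wr)[1/2]$ for each $n\in\Zb$: by Theorem \ref{theo:fields}, multiplication by $2^a$ identifies it with $\Cr(Y,\Ir^{n+a})$ for $a$ large.

Let $\iota:Y(\Rb)\to Y$ be the inclusion. By \cite{Jac}, the complexes $\Cr(U,\Rr^n)$, for $U\subseteq Y$ open, form a flasque resolution of $\iota_*(2^n\Zb(L))$. The functor $\iota_*$ is exact on semialgebraically constructible sheaves and preserves their cohomology. This is \cite[Theorem 19.2]{Sch}, combined with the comparison between $Y(\Rb)$ and the real spectrum \cite{Delfs}. Hence
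\[\Hr^c(\Cr(Y,\Rr^n))=\Hr^c(Y(\Rb),2^n\Zb(L)),\]
and $\gamma_n^c$ is the map induced by $\sign:\Cr(Y,\Ir^n)\to\Cr(Y,\Rr^n)$, divided by $2^n$.

We write $\overline\Ir^q=\Ir^q/\Ir^{q+1}$ and $\overline\Rr^q=\Rr^q/\Rr^{q+1}$. An element of $\overline\Rr^q(\kappa(y))$ is a semialgebraic subset of $\overline{\{y\}}(\Rb)$, taken modulo subsets of dimension $<\dim\overline{\{y\}}$. Residues record jumps across divisors and transfers sum over fibres. Thus $\Cr(Y,\overline\Rr^n)$ is the complex of semialgebraic chains of $Y(\Rb)$ with closed supports and coefficients in $\Zb/2$, graded by codimension.

\subsection{Nash constructible functions}

Let $Y$ be projective. A function $Y(\Rb)\to\Zb$ is \emph{Nash constructible} if it is an integral linear combination of functions
\begin{equation}\label{eq:nash}
y\longmapsto\chi(f^{-1}(y)\cap V),
\end{equation}
where $f:Z\to Y$ is a morphism of projective varieties and $V$ is a union of connected components of $Z(\Rb)$. For $m+p\geqslant0$, a semialgebraic $m$-chain modulo $2$ belongs to $\mathcal N_pC_m$ if, away from a set of dimension $<m$, it is the reduction of $2^{-m-p}\varphi$ for a Nash constructible function $\varphi$ divisible by $2^{m+p}$ there. One puts $\mathcal N_pC_m=0$ for $m+p<0$.

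\begin{theo}[McCrory--Parusi\'nski]\label{theo:MP}
If $Y$ is smooth and projective, then $\Hr_m(\mathcal N_pC_*)\to\Hr_m(Y(\Rb),\Zb/2)$ is bijective whenever $m+p\geqslant0$.
\end{theo}

Indeed, it is proved in \cite[\S\S2--3]{MP1} that the filtration $\mathcal N$ represents the weight complex, and the weight complex of a smooth projective variety is its chain complex with the canonical filtration \cite[Theorem 1.1]{MP1}.

\subsection{The corner filtration}\label{subsec:corner}

From now on, $X$ is a smooth variety of dimension $d$ with a line bundle $\Lc$. Choose a smooth projective compactification $\overline X$ whose boundary $D_1\cup\cdots\cup D_\ell$ is a strict normal crossings divisor, and extend $\Lc$ to $\overline X$. Put $M=\overline X(\Rb)$. For $J\subseteq\{1,\ldots,\ell\}$, let
\[D_J=\bigcap_{i\in J}D_i,\qquad X_J=\overline X\setminus\bigcup_{i\in J}D_i,\]
so that $D_\emptyset=\overline X$. Let $j_J:X_J(\Rb)\to M$ and $j:X(\Rb)\to M$ be the inclusions. Orthants are contractible, hence $\Hr^c(M,j_*\Zb(L))=\Hr^c(X(\Rb),\Zb(L))$.

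\begin{defi}
For $k\in\Zb$, we put
\[\Fsc_k=\sum_J2^{\max(|J|-k,\,0)}\,j_{J*}\Zb(L)\ \subseteq\ j_*\Zb(L).\]
The groups $\Wc_k^c$ and $\Htop^{c,n}(X,\Lc)$ are defined from these sheaves as in the introduction, for all $k,n\in\Zb$.
\end{defi}

The stalks of $\Fsc_k$ are given by the congruences of the introduction. We have $2\Fsc_{k+1}\subseteq\Fsc_k\subseteq\Fsc_{k+1}$, and $\Fsc_k=2^{-k}\Fsc_0$ for $k\leqslant0$. The natural map $\Htop^{c,n}(X,\Lc)\to\Hr^c(X(\Rb),\Zb(L))$ has image $\Wc_{n-c}^c$.

\begin{exe}
If $X(\Rb)$ is compact, the boundary has no real points and $\Wc_0^c=\Hr^c(X(\Rb),\Zb(L))$. At the other extreme, let $X=\mathbb G_m^d\subseteq(\Pb^1)^d$. Then $\Wc_0^0$ has as a basis the functions $2^{|J|}\prod_{i\in J}\mathbf 1_{\{t_i<0\}}$, and the quotient of $\Hr^0(X(\Rb),\Zb)$ by $\Wc_0^0$ contains an element of order $2^d$.
\end{exe}

\begin{exe}
Let $X=\Abb^2\setminus0$, compactified by the blow-up of $\Pb^2$ at the origin. The sheaf $j_*\Zb/\Fsc_0$ is the constant sheaf $\Zb/2$ on the two boundary circles. The map from $\Hr^1(X(\Rb),\Zb)=\Zb$ to the cohomology of either circle is the transfer of its connected double cover. Hence $\Wc_0^1=2\Zb$, which is the image found in \cite[Example 6.11]{Ler}.
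\end{exe}

\section{The Nash complex}\label{sec:nash}

\subsection{Construction}

Let $Z$ be a smooth projective model of a function field $E$, and let $V$ be a union of connected components of $Z(\Rb)$. By the Stone--Weierstrass theorem, there is an $h\in E^\times$, regular along $Z(\Rb)$, which is negative on $V$ and positive on $Z(\Rb)\setminus V$. The function on $\Sper E$ defined by $V$ is therefore
\begin{equation}\label{eq:idempotent}
\mathbf 1_V=\tfrac12\sign\langle1,-h\rangle.
\end{equation}

\begin{defi}
For a function field $K$, let $\Nr(K)\subseteq\Rr^0(K)$ be the subgroup generated by the elements $\tr_{E/K}(\mathbf 1_V\cdot\sign\langle g\rangle)$, where $E/K$ is finite, $V$ is as above and $g\in E^\times$. For $q\in\Zb$, put $\Nr^q(K)=\Nr(K)\cap\Rr^q(K)$ and $\overline\Nr^q=\Nr^q/\Nr^{q+1}$.
\end{defi}

These groups are stable under multiplication by signs, so they can be twisted. They share with the groups $\Ir^q$, but not with the groups $\Rr^q$, the property of being \emph{independent of $q$ for $q\leqslant0$}.

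\begin{lem}\label{lem:sandwich}
For all $q\in\Zb$, we have $\sign\Ir^q(K)\subseteq\Nr^q(K)$ and $2\Nr^q(K)\subseteq\sign\Ir^{q+1}(K)$.
\end{lem}

\begin{proof}
For the first inclusion, take $E=K$ and $V=Z(\Rb)$. By \eqref{eq:idempotent}, every element of $2\Nr^q(K)$ is the signature of a Witt class. It also lies in $\Rr^{q+1}(K)$, so Theorem \ref{theo:fields} gives the second inclusion.
\end{proof}

\begin{lem}
For every smooth variety $Y$, the groups $\Nr^{n-p}(\kappa(y),\Lambda_y\otimes\Lc)$ form a subcomplex $\Cr(Y,\Nr^n)$ of $\Cr(Y,\Rr^n)$.
\end{lem}

\begin{proof}
We may assume that $Y$ is projective, and it suffices to show that the differential of $\Cr(Y,\Wr)[1/2]$ preserves the groups $\Nr$. Consider a generator $\tr_{E/\kappa(y)}(\mathbf 1_V\langle g\rangle)$. After blowing up the model $Z$ of $E$, we have a morphism $Z\to Y$. Proper pushforward commutes with the differentials \cite{Fas}. The differential of our generator is therefore a sum of transfers of the residues $\partial_z(\mathbf 1_V\langle g\rangle)$, for $z\in Z^{(1)}$.

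If $\kappa(z)$ is not formally real, this residue is zero because $\Wr(\kappa(z))[1/2]=0$. Otherwise the function $h$ of \eqref{eq:idempotent} is a unit at $z$, and the residue is $\mathbf 1_{V'}\,\partial_z\langle g\rangle$, where $V'$ is the inverse image of $V$ in a resolution of $\overline{\{z\}}$. Since $\partial_z\langle g\rangle$ is zero or of rank one, the residue lies in $\Nr(\kappa(z))$. Transfers preserve the groups $\Nr$ by definition.
\end{proof}

\begin{lem}\label{lem:germs}
Let $Y$ be an integral projective variety with function field $K$. Then $\Nr(K)$ is the group of generic germs of Nash constructible functions on $Y(\Rb)$.
\end{lem}

\begin{proof}
The element $\tr_{E/K}\mathbf 1_V$ is the germ of a function \eqref{eq:nash} with $f$ generically finite. Every generator of $\Nr(K)$ is a combination of such elements, because $1+\sign\langle g\rangle$ is the transfer of $1$ from $E[t]/(t^2-g)$.

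Conversely, consider a function \eqref{eq:nash}. By resolution of singularities, additivity of the Euler characteristic and induction on $\dim Z$, we may assume that $Z\subseteq\Pb^N$ is smooth and connected. We may also assume that $f$ is dominant, as otherwise the germ is zero. Let $U$ be the complement of the quadric $\sum x_i^2=0$ in the generic fibre of $f$. It is smooth and affine over $K$, so it carries a $1$-form whose zero scheme is finite \'etale over $K$. At a zero with residue field $E$, the Jacobian determinant of this form is a well-defined class $g_E\in E^\times/E^{\times2}$. Spread these data out over a dense open subset of $Y$, and apply the Poincar\'e--Hopf theorem to the compact manifolds $f^{-1}(y)\cap V$. We find that the germ of \eqref{eq:nash} is $\sum_E\tr_{E/K}(\mathbf 1_{V_E}\sign\langle g_E\rangle)$, where $V_E$ is the inverse image of $V$ in a smooth projective model of $E$ mapping to $Z$.
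\end{proof}

\subsection{The projective case}

In the rest of this section, the letter $A$ stands for $\Ir$ or $\Nr$, unless stated otherwise.

\begin{defi}
A smooth projective variety $Y$ is \emph{$A$-pure} if, for every line bundle on $Y$ and every $q\in\Zb$, the cone of $\Cr(Y,A^q)\to\Cr(Y,\Rr^q)$ has no cohomology in degrees $\leqslant q$. Equivalently, this map is bijective on $\Hr^p$ for $p\leqslant q$ and injective on $\Hr^{q+1}$.
\end{defi}

\begin{prop}\label{prop:pure}
Every smooth projective variety $Y$ is $\Nr$-pure. If the Chow motive of $Y$ is a sum of Tate motives, then $Y$ is also $\Ir$-pure.
\end{prop}

\begin{proof}
Let $Q^q$ be the cone in question, and let $\overline Q^q$ be the cone of $\Cr(Y,\overline A^q)\to\Cr(Y,\overline\Rr^q)$. There are exact triangles $Q^{q+1}\to Q^q\to\overline Q^q$. For $q>\dim Y$, the complex $Q^q$ is acyclic by Theorem \ref{theo:fields} and Lemma \ref{lem:sandwich}. By descending induction on $q$, it is enough to prove that $\overline Q^q$ has no cohomology in degrees $\leqslant q$. The complex $\Cr(Y,\overline A^q)$ vanishes in degrees $>q$. So we only have to check that
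\begin{equation}\label{eq:mod2}
\Hr^p(\Cr(Y,\overline A^q))\longrightarrow\Hr^p(Y(\Rb),\Zb/2)
\end{equation}
is bijective for $p\leqslant q$.

For $A=\Nr$, Lemma \ref{lem:germs}, applied to the integral subvarieties of $Y$, identifies $\Cr(Y,\overline\Nr^q)^p$ with $\mathcal N_{q-\dim Y}C_{\dim Y-p}$. The claim is then Theorem \ref{theo:MP}.

For $A=\Ir$, the Milnor conjecture identifies $\overline\Ibf^q$ with the Bloch--Ogus sheaf $\Hsc^q$. The map \eqref{eq:mod2} becomes the product with $(-1)^a$ from $\Hr^p(Y,\Hsc^q)$ to $\Hr^p(Y,\Hsc^{q+a})$, for $a$ large. It is compatible with Chow correspondences. Only the Tate summands in codimension $p$ contribute, and on each of them it is the map $\Hr^{q-p}_{\text{\'et}}(\Rb,\Zb/2)\to\Hr^{q+a-p}_{\text{\'et}}(\Rb,\Zb/2)$. This map is bijective for $p\leqslant q$.
\end{proof}

\subsection{The general case}

We return to the notation of \S\ref{subsec:corner}, and we allow $A=\Rr$ for the following construction. Let $\Cr_J(A^n)$ be the subcomplex of $\Cr(\overline X,A^n)$ supported on $D_J$. By d\'evissage,
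\begin{equation}\label{eq:devissage}
\Cr_J(A^n)^{p+|J|}=\Cr(D_J,A^{n-|J|})^p,
\end{equation}
where the twist on the right is the product of $\Lc$ with the determinant of the normal bundle.

Let $n_0\leqslant n_1\leqslant\cdots$ be integers. The alternating sums of the inclusions define a double complex
\begin{equation}\label{eq:gysin}
\cdots\longrightarrow\bigoplus_{|J|=2}\Cr_J(A^{n_2})\longrightarrow\bigoplus_{|J|=1}\Cr_J(A^{n_1})\longrightarrow\Cr(\overline X,A^{n_0}).
\end{equation}
By \eqref{eq:devissage}, its total complex has a finite filtration whose graded pieces are sums of the complexes $\Cr(D_J,A^{n_{|J|}-|J|})$, with no shift.

We denote the total complex by $\Gr(A;n)$ when every $n_r$ equals $n$. In that case, restriction to $X$ is a quasi-isomorphism
\[\Gr(A;n)\longrightarrow\Cr(X,A^n).\]
Indeed, a point $x\in\overline X$ contributes to a row of \eqref{eq:gysin} the augmented chain complex of the simplex with vertex set $\{i:x\in D_i\}$, and this is acyclic unless $x\in X$.

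The strata of large codimension occur in $\Gr(A;n)$ with an index $n-|J|$ too small for purity to apply in degree $c$. We correct this by raising their index to $c$.

\begin{defi}
For $n,c\in\Zb$, let $\Gr(A;n,c)\subseteq\Gr(A;n)$ be the total complex of \eqref{eq:gysin} for $n_r=\max(n,c+r)$.
\end{defi}

The next two lemmas show that this operation is harmless on the algebraic side, whereas on the topological side it imposes exactly the corner congruences.

\begin{lem}\label{lem:truncate}
For $A=\Ir$ or $\Nr$, the inclusions induce a surjection followed by an isomorphism:
\[\Hr^c(\Gr(A;n,c))\twoheadrightarrow\Hr^c(\Gr(A;n,c-1))\xrightarrow{\ \sim\ }\Hr^c(\Cr(X,A^n)).\]
\end{lem}

\begin{proof}
In degree $p$, the stratum $D_J$ contributes groups $A^{\max(n-|J|,c)-p}$ to $\Gr(A;n,c)$, and groups $A^{n-|J|-p}$ to $\Gr(A;n)$. If $p\geqslant c$, the two indices are either equal or both $\leqslant0$. Hence $\Gr(A;n,c)$ coincides with $\Gr(A;n)$ in degrees $\geqslant c$. Likewise $\Gr(A;n,c-1)$ coincides with it in degrees $\geqslant c-1$.
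\end{proof}

\begin{lem}\label{lem:topological}
There are isomorphisms $\Hr^p(\Gr(\Rr;n,c))\cong\Hr^p(M,2^n\Fsc_{n-c})$, compatible with the inclusions as $c$ varies and with the maps to $\Hr^p(X(\Rb),2^n\Zb(L))$.
\end{lem}

\begin{proof}
Restricting to open subsets of $\overline X$, we view all these complexes as complexes of flasque Zariski sheaves. Each $\Cr(D_J,\Rr^q)$ has cohomology sheaves in degree $0$ only. So $\Gr(\Rr;n,c)$ is a resolution of a sheaf $\Hsc$. Since $\Gr(\Rr;n)$ resolves $\iota_*j_*(2^n\Zb(L))$, the sheaf $\Hsc$ is a subsheaf of the latter.

Fix $J$, and let $\Gr_J$ be the subcomplex of $\Gr(\Rr;n,c)$ formed by the terms $\Cr_{J'}(\Rr^{n_{|J|}})$ with $J'\subseteq J$. It is the complex with constant index $n_{|J|}$ attached to the open subset $X_J$ of $\overline X$. It therefore resolves
\[\Hsc_J=\iota_*j_{J*}(2^{n_{|J|}}\Zb(L)).\]
The terms with $J'\ne J$ form a subcomplex of $\Gr_J$ with no cohomology sheaf in degree $1$. Hence $\Hsc_J$ surjects onto the cohomology sheaf of the piece of $\Gr(\Rr;n,c)$ indexed by $J$. Induction along the filtration by $|J|$ now gives $\Hsc=\sum_J\Hsc_J$.

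Finally, $n_{|J|}=n+\max(|J|-(n-c),0)$. Since $\iota_*$ is exact on constructible sheaves, we get $\Hsc=\iota_*(2^n\Fsc_{n-c})$. The lemma follows because $\iota_*$ preserves cohomology.
\end{proof}

\begin{theo}\label{theo:comparison}
Let $A=\Ir$ or $\Nr$, and suppose that every $D_J$, including $D_\emptyset=\overline X$, is $A$-pure. Then for all $c\geqslant0$ and $n\in\Zb$, the signature divided by $2^n$ induces an isomorphism
\[\Hr^c(\Cr(X,A^n))\xrightarrow{\ \sim\ }\Htop^{c,n}(X,\Lc)\]
compatible with the maps to $\Hr^c(X(\Rb),\Zb(L))$. For $A=\Nr$, the hypothesis always holds.
\end{theo}

\begin{proof}
Lemma \ref{lem:topological} and division by $2^n$ give a commutative square
\[\begin{array}{ccc}
\Hr^c(\Gr(A;n,c))&\longrightarrow&\Hr^c(\Gr(A;n,c-1))\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\Hr^c(M,\Fsc_{n-c})&\longrightarrow&\Hr^c(M,\Fsc_{n-c+1}).
\end{array}\]
Every stratum occurs in $\Gr(A;n,c)$ with an index $\geqslant c$. By purity, the cone of $\Gr(A;n,c)\to\Gr(\Rr;n,c)$ has no cohomology in degrees $\leqslant c$, so the left vertical map is bijective. The same argument with $c-1$ in place of $c$ shows that the right vertical map is injective. By Lemma \ref{lem:truncate}, the top map is surjective and its target is $\Hr^c(\Cr(X,A^n))$. This group is thus identified with the image of the bottom map. The last assertion is Proposition \ref{prop:pure}.
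\end{proof}

\begin{cor}
The groups $\Htop^{c,n}(X,\Lc)$ and $\Wc_k^c$ depend neither on $\overline X$ nor on the extension of $\Lc$. They are unchanged if $X$ is replaced by a Zariski neighbourhood of $X(\Rb)$.
\end{cor}

\begin{proof}
The complexes $\Cr(X,\Nr^n)\subseteq\Cr(X,\Rr^n)$ only involve the points of $X$ with formally real residue field.
\end{proof}

\section{Torsion in Witt groups of function fields}\label{sec:torsion}

The level of a field that is not formally real is the least number of squares adding up to $-1$; it is a power of $2$. For function fields of transcendence degree $e$, Pfister \cite{Pfi} bounded it by $2^e$; see \cite[\S1.3]{BW} for improvements under geometric hypotheses. We need a bound linear in $e$.

Let $B_e=(\Pb^1_\Rb)^e$, and let $\mathcal R_e$ be the ring of rational functions on $B_e$ with no pole on $B_e(\Rb)$. It is integrally closed. We call an element of $\mathcal R_e$ \emph{positive} if it is $>0$ on all of $B_e(\Rb)$. For a finite $\mathcal R_e$-algebra $S$, let $\Omega(S)$ be the space of complex points of $S$ lying over $B_e(\Rb)$. This is a compact semialgebraic set of dimension $\leqslant e$, on which complex conjugation acts.

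\begin{lem}\label{lem:approx}
Every continuous function $\psi:\Omega(S)\to\Cb$ commuting with conjugation is a uniform limit of elements of $S$.
\end{lem}

\begin{proof}
On each fibre of $\Omega(S)\to B_e(\Rb)$, the function $\psi$ agrees with an element of $S$, by the Chinese remainder theorem. By compactness, this element is close to $\psi$ on all nearby fibres. Combine finitely many such elements by a partition of unity on $B_e(\Rb)$, and approximate the members of the partition by elements of $\mathcal R_e$.
\end{proof}

\begin{lem}\label{lem:norm}
For each $N\geqslant1$ there is an $\varepsilon_N>0$ with the following property. Let $P\in\mathcal R_e[T]$ be monic of degree $N$, and assume that at every point of $B_e(\Rb)$ all complex roots of $P$ lie within $\varepsilon_N$ of $1$. If $u$ is a root of $P$ in an $\mathcal R_e$-algebra $S$, then
\[a^2-ub^2+f=0\]
for some $a,b\in S$ and some positive $f\in\mathcal R_e$.
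\end{lem}

\begin{proof}
The product
\[\Phi(u_1,\ldots,u_N)=\prod_{\epsilon\in\{\pm1\}^N}\Big(N-1-\sum_{i=1}^N\epsilon_i\sqrt{u_i}\Big)\]
is a symmetric polynomial with integer coefficients. At $(1,\ldots,1)$, exactly one factor equals $-1$ and the others are positive. Choose $\varepsilon_N$ so that $\Phi$ has negative real part on the polydisc of radius $\varepsilon_N$ around that point. The value of $-\Phi$ at the roots of $P$ is then a positive element $f$ of $\mathcal R_e$.

Grouping the factors according to $\epsilon_1$ gives $\Phi=\alpha^2-u_1\beta^2$, with $\alpha$ and $\beta$ symmetric in $u_2,\ldots,u_N$. The ring of such polynomials is obtained from the ring of symmetric polynomials by adjoining a root $u_1$ of the universal monic polynomial. We may therefore specialise the identity to $(P,u)$.
\end{proof}

\begin{lem}\label{lem:torus}
For $e\geqslant1$, every positive $f\in\mathcal R_e$ is a sum of $2e$ squares in $\Rb(B_e)$.
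\end{lem}

\begin{proof}
The case $e=1$ is classical. Let $e\geqslant2$, put $F=\Rb(B_{e-1})$, and let $x$ be the last coordinate. In lowest terms, $f$ is a quotient of two multihomogeneous forms of the same multidegree without real zeros. Dividing each form by its leading coefficient in $x$, we get
\[f=f_\infty\,g_1/g_2.\]
Here $f_\infty\in\mathcal R_{e-1}$ is positive, and $g_1,g_2\in\mathcal R_{e-1}[x]$ are monic of equal degree, with no real root at any point of $B_{e-1}(\Rb)$. Put $g=g_1g_2$.

By Lemma \ref{lem:approx}, there is a $v\in\mathcal R_{e-1}[x]/(g)$ close to $\sqrt{-1}$ at the roots in the upper half-plane, and close to $-\sqrt{-1}$ at the others. There is also a $w\in\mathcal R_{e-1}$ close to $f_\infty^{-1/2}$. Apply Lemma \ref{lem:norm} to the element $u=(-v^2,f_\infty w^2)$ of the free algebra $\mathcal R_{e-1}[x]/(g)\times\mathcal R_{e-1}$, and to its characteristic polynomial. We obtain a single positive $f'\in\mathcal R_{e-1}$ satisfying relations
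\[a_1^2+(vb_1)^2+f'\equiv0\pmod g,\qquad a_2^2+f'=f_\infty(wb_2)^2.\]

Consider the Pfister form $\pi=\langle1,1,f',f'\rangle$ over $F$. By the second relation, $\pi$ represents $f_\infty$. By the first, it is hyperbolic over every residue field of $F[x]/(g)$. Hence $\pi\otimes\langle1,-g\rangle$ has no residues on $\Abb^1_F$, and it comes from $\Wr(F)$ by Milnor's exact sequence. It vanishes over $F((1/x))$ because $g$ is monic of even degree, so it is zero. Thus $\pi$ represents $g$ over $F(x)$.

The nonzero values of $\pi$ form a group, so $\pi$ represents $f$. That is, $f=\sigma+f'\sigma'$, where $\sigma$ and $\sigma'$ are sums of two squares. By induction $f'$ is a sum of $2e-2$ squares. Grouping these in pairs, we see that $f'\sigma'$ is a sum of $2e-2$ squares as well.
\end{proof}

\begin{prop}\label{prop:level}
A function field $K$ of transcendence degree $e$ that is not formally real has level at most $3e+1$.
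\end{prop}

\begin{proof}
We may assume that $e\geqslant1$. Let $Y$ be a smooth projective model of $K$; it has no real points. Choose successively real pencils $\Lambda_1,\ldots,\Lambda_e$ of hypersurfaces of degree $e$ in the ambient projective space, such that $Y\cap H_1\cap\cdots\cap H_i$ has dimension $e-i$ for all complex members $H_1\in\Lambda_1,\ldots,H_i\in\Lambda_i$. This is possible: containing a given variety of positive dimension imposes at least $e+1$ conditions, and the components to be avoided at step $i$ vary in a family of dimension $i-1$. The bad hypersurfaces thus have codimension $\geqslant2$, and a general line misses them.

The incidence variety in $Y\times\Lambda_1\times\cdots\times\Lambda_e=Y\times B_e$ is finite over $B_e$, and one of its components is birational to $Y$. That component gives a finite $\mathcal R_e$-algebra $S$, with fraction field $K$, such that conjugation acts freely on $\Omega(S)$. Since $\dim\Omega(S)\leqslant e$ and the $e$-sphere is $(e-1)$-connected, there is a continuous map $\psi=(\psi_0,\ldots,\psi_e)$ from $\Omega(S)$ to the unit sphere of $\Rb^{e+1}$ with $\psi(\overline z)=-\psi(z)$.

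By Lemma \ref{lem:approx}, we can approximate the functions $\sqrt{-1}\,\psi_i$ by elements $v_i\in S$ so closely that $u=-\sum v_i^2$ is within $\varepsilon_N$ of $1$ on $\Omega(S)$, where $N=[K:\Rb(B_e)]$. The characteristic polynomial of $u$ has coefficients in $\mathcal R_e$, as this ring is integrally closed. Its roots at real points are values of $u$ on $\Omega(S)$, by lying-over for $\mathcal R_e[u]\subseteq S$. Lemma \ref{lem:norm} now gives
\[a^2+\sum_{i=0}^e(bv_i)^2+f=0\]
with $f\in\mathcal R_e$ positive. By Lemma \ref{lem:torus}, this is a nontrivial relation between $3e+2$ squares of $K$.
\end{proof}

For $e\geqslant0$, put
\[\nu(e)=\lfloor\log_2(12e+4)\rfloor.\]

\begin{cor}\label{cor:torsion}
If $K$ is a function field of transcendence degree $\leqslant e$, then $2^{\nu(e)-1}$ kills the torsion subgroup of $\Wr(K)$.
\end{cor}

\begin{proof}
Let $\pi$ be the Pfister form $2^{\nu(e)-1}\langle1\rangle$. Levels being powers of $2$, Proposition \ref{prop:level} shows that $\pi$ is hyperbolic over every function field of transcendence degree $\leqslant e$ that is not formally real. It remains to treat the case where $K$ is formally real. The torsion ideal is then generated by the forms $\langle1,-f\rangle$ with $f$ a nonzero sum of squares. For such an $f$, the anisotropic form $\pi$ becomes hyperbolic over $K(\sqrt{-f})$. It therefore contains a scalar multiple of $\langle1,f\rangle$, so it represents $f$ and $\pi\otimes\langle1,-f\rangle=0$.
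\end{proof}

\section{The image of the quadratic real cycle class map}\label{sec:image}

We keep the notation of \S\ref{subsec:corner}. The signature $\Cr(X,\Ir^n)\to\Cr(X,\Nr^n)$ and Theorem \ref{theo:comparison} define a homomorphism
\[\theta_n^c:\Hr^c(X,\Ibf^n(\Lc))\longrightarrow\Hr^c(\Cr(X,\Nr^n))\cong\Htop^{c,n}(X,\Lc),\]
through which $\gamma_n^c$ factors.

\begin{theo}\label{theo:main}
Let $0\leqslant c\leqslant d$ and $n\geqslant0$, and put $\nu=\nu(d-c)$.
\begin{enumerate}
\item The kernel and the cokernel of $\theta_n^c$ are killed by $2^\nu$.
\item We have $\Wc^c_{n-c-\nu}\subseteq\Im\gamma_n^c\subseteq\Wc^c_{n-c}$. In particular, $2^\nu\Wc_0^c\subseteq\Im\widetilde\gamma^c\subseteq\Wc_0^c$.
\item If the Chow motive of every $D_J$ is a sum of Tate motives, then $\theta_n^c$ is bijective and $\Im\gamma_n^c=\Wc_{n-c}^c$.
\end{enumerate}
\end{theo}

\begin{proof}
The residue fields occurring in degrees $c$ and $c+1$ have transcendence degree $\leqslant d-c$. By Corollary \ref{cor:torsion}, a cochain of $\Cr(X,\Wr)$ with zero signature in either of these degrees is killed by $2^{\nu-1}$.

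Let $q\in\Zb$ and let $z\in\Cr(X,\Nr^q)^c$ be a cocycle. By Lemma \ref{lem:sandwich}, we have $2z=\sign w$ for some $w\in\Cr(X,\Ir^{q+1})^c$. The cochain $\partial w$ has zero signature. Hence
\begin{equation}\label{eq:lift}
2^{\nu-1}w\text{ is a cocycle of }\Cr(X,\Ir^{q+\nu}),\text{ with signature }2^\nu z.
\end{equation}
For $q=n$, this shows that $2^\nu$ kills the cokernel of $\theta_n^c$. For $q=n-\nu$, it gives
\[\gamma_n^c[2^{\nu-1}w]=2^{-q}[z].\]
By Theorem \ref{theo:comparison}, the classes $2^{-q}[z]$ fill out $\Wc^c_{q-c}$. This proves the first inclusion of (2), and the second holds because $\gamma_n^c$ factors through $\theta_n^c$. The statement about $\widetilde\gamma^c$ follows, since $\Wc^c_{-\nu}=2^\nu\Wc^c_0$ and $\widetilde{\CH}^c(X,\Lc)\to\Hr^c(X,\Ibf^c(\Lc))$ is surjective \cite[\S2.3]{Ler}.

Next, let $w\in\Cr(X,\Ir^n)^c$ be a cocycle whose class is killed by $\theta_n^c$. Then $\sign w=\partial z$ for some $z\in\Cr(X,\Nr^n)^{c-1}$. Write $2z=\sign w'$ with $w'\in\Cr(X,\Ir^n)^{c-1}$. The cochain $2w-\partial w'$ has zero signature, so $2^\nu w=\partial(2^{\nu-1}w')$. This completes the proof of (1).

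Assertion (3) follows from Proposition \ref{prop:pure} and Theorem \ref{theo:comparison} with $A=\Ir$.
\end{proof}

\begin{exe}
The hypothesis of (3) is satisfied, for a suitable $\overline X$, by smooth split toric varieties, by complements of arrangements of real linear subspaces, and by the moduli spaces $M_{0,N}$. One uses respectively a toric compactification, a wonderful compactification, and $\overline M_{0,N}$. For these varieties, the theorem computes all the groups $\Hr^c(X,\Ibf^n(\Lc))$ and all the maps $\gamma_n^c$. For instance, as $\Fsc_k=2^{-k}\Fsc_0$ for $k\leqslant0$, it gives
\[\Hr^0(X,\Wbf(\Lc))\cong\Hr^0(M,\Fsc_0),\qquad\Hr^c(X,\Wbf(\Lc))\cong2\,\Hr^c(M,\Fsc_0)\quad(c\geqslant1).\]
\end{exe}

The theorem also explains where the exponent $2^{d-c}$ comes from, and when it can be lowered.

\begin{cor}\label{cor:exponents}
Let $r$ be the largest number of divisors $D_i$ passing through a real point of $\overline X$, and put $\rho=\min(r,d-c)$. Then the kernel and the cokernel of $\gamma_n^c$ are killed by $2^{\nu+\max(\rho+c-n,\,0)}$, and $\gamma_n^c$ is surjective for $n\geqslant c+\rho+\nu$.
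\end{cor}

\begin{proof}
The sheaf $j_*\Zb(L)/\Fsc_k$ is supported on the real points of the $D_J$ with $|J|=k+1$. It vanishes for $k\geqslant r$, and its support has dimension $<c$ for $k\geqslant d-c$. Thus for $k\geqslant\rho$, the group $\Hr^c(M,\Fsc_k)$ surjects onto $\Hr^c(X(\Rb),\Zb(L))$, and $\Hr^c(M,\Fsc_{k+1})$ injects into it. So the map
\[\Htop^{c,c+k}(X,\Lc)\longrightarrow\Hr^c(X(\Rb),\Zb(L))\]
is bijective for $k\geqslant\rho$. For $k<\rho$, its kernel and cokernel are killed by $2^{\rho-k}$, because multiplication by this integer sends $\Fsc_{\rho+1}$ into $\Fsc_{k+1}$ and $\Fsc_\rho$ into $\Fsc_k$. Now apply Theorem \ref{theo:main}.
\end{proof}

In particular, the kernel of $\gamma_c^c$ is killed by $2^{d-c+\nu}$, to be compared with the bound $2^{2(d-c+1)}$ of \cite[Proposition 6.2]{Ler}. If $X(\Rb)$ is compact, then $r=0$ and $2^\nu$ kills $\Coker\widetilde\gamma^c$; note that $\nu<d-c$ as soon as $d-c\geqslant7$. The linear growth of the error term cannot be improved:

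\begin{prop}\label{prop:optimal}
For all $0\leqslant c<d$, there are a smooth projective variety $X$ of dimension $d$ and a line bundle $\Lc$ on $X$ such that $\Wc_0^c/\Im\widetilde\gamma^c$ contains an element of order $>d-c$.
\end{prop}

\begin{proof}
Let $q$ be the power of $2$ with $q\leqslant d-c<2q$. Let $Y$ be a smooth projective compactification of the smooth affine hypersurface
\[x_1^2+\cdots+x_q^2=P(t),\qquad P(t)=-(t^2-1)(t^2-4).\]
It has dimension $q$, and $Y(\Rb)$ has two components, lying over $[-2,-1]$ and $[1,2]$. We claim that the two signatures of any $w\in\Hr^0(Y,\Wbf)$ are congruent modulo $2q$. For $q=1$, both are congruent to the rank.

Let $q\geqslant2$. The generic fibre over the $t$-line is birational to the quadric defined by $q\langle1\rangle\perp\langle-P\rangle$, a Pfister neighbour. It is therefore stably birational to a Pfister quadric. By a theorem of Kahn and Sujatha \cite{KS}, the unramified Witt group of a Pfister quadric over a field of characteristic $0$ comes from the ground field. Hence $w$ is the image of some $w_0\in\Wr(\Rb(t))$. For $t_0\in[-1,1]$, the affine fibre over $t_0$ is an integral divisor with uniformiser $t-t_0$. By Pfister's computation of the levels of generic sums of squares \cite[Chapter XI]{Lam}, its function field has level $q$ if $P(t_0)<0$, and level $q/2$ if $P(t_0)=0$. The residue $\partial_{t_0}w_0\in\Wr(\Rb)=\Zb$ vanishes over that field, so it is divisible by $q$. The signature of $w_0$ jumps by $2\partial_{t_0}w_0$ at $t_0$, and the claim follows.

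Now take $X=Y\times\Pb^{d-c-q}\times\Pb^c$, and let $\Lc$ be the pullback of the canonical bundle of $\Pb^c$. Restrict to a real point of $\Pb^{d-c-q}$, then push forward along $\Pb^c$. These operations commute with the real cycle class maps \cite{HWXZ}. They send $\Wc_0^c=\Hr^c(X(\Rb),\Zb(L))$ onto $\Hr^0(Y(\Rb),\Zb)=\Zb^2$, and they send $\Im\widetilde\gamma^c$ to pairs that are congruent modulo $2q$. So $\Wc_0^c/\Im\widetilde\gamma^c$ surjects onto $\Zb/2q$.
\end{proof}

\begin{rema}
Theorem \ref{theo:main} does not determine the finite group $\Wc_0^c/\Im\widetilde\gamma^c$ for an individual variety. The topology of the real compactification cannot do so: for projective $X$, the image reduces modulo $2$ to algebraic classes, and these vary in families. By Theorem \ref{theo:comparison}, the quotient can be nonzero only if some projective stratum fails to be $\Ir$-pure. For $d-c=m\geqslant1$, its largest possible exponent is a power of $2$ in the interval $(m,12m+4]$. We leave the exact value open.
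\end{rema}

\end{document}
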